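# Hilbert–Kunz multiplicity and tight closure in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let k be a field of characteristic p. We prove that every two-dimensional Noetherian local ring of characteristic p with residue field k has rational Hilbert–Kunz multiplicity if and only if k is algebraic over 𝔽_p. Over every other field we construct a two-dimensional hypersurface with transcendental multiplicity. In the algebraic case we also determine the form of all Hilbert–Kunz functions in dimension two. For excellent two-dimensional domains with such residue fields, we prove that tight closure equals plus closure. No grading is assumed.

## 1. Introduction

All rings have prime characteristic p, and q = p^e. Let (R,𝔪,k) be a Noetherian local ring, I an 𝔪-primary ideal, and M a finitely generated module. The Hilbert–Kunz function is e ↦ ℓ(M/I^{[q]}M). Monsky [Mo] proved that

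$$e_{HK}(I)=\lim_{e\to\infty}\ell(R/I^{[q]})/q^{\dim R}$$

exists, and that it is an integer in dimension one. We write e_HK(R) = e_HK(𝔪).

### Previous results

*Rationality.* In dimension two, Brenner [B1] and Trivedi [Tri] proved rationality in the graded case. For normal graded rings over $\overline{\mathbb F}_p$, Brenner [B2] showed that the Hilbert–Kunz function is αq² plus an eventually periodic term. Without a grading, rationality was known for special classes, including rings of finite Cohen–Macaulay type [Se] and surfaces z^D = f(x,y) over finite fields [MT]. Brinkmann [Br] computed the Hilbert–Kunz functions of the ADE singularities.

For excellent normal two-dimensional rings with perfect residue field, Huneke, McDermott and Monsky [HMM] obtained the form αq² + βq + O(1), with α and β real. They suspected that the bounded term is always eventually periodic.

*Irrationality.* The known examples have higher dimension. Brenner [B4] obtained irrational multiplicities starting from a module over a three-dimensional ring. Das, Landsittel and Pham obtained transcendental ones for graded rings over uncountable fields (see [Tru, §1]). Truong [Tru], proving a conjecture of Monsky, gave hypersurfaces over 𝔽₂ with irrational multiplicity in dimension four and transcendental multiplicity in dimension seven.

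*Tight closure.* Let R⁺ be the integral closure of a domain R in an algebraic closure of its fraction field. Smith [Sm] proved I\* = IR⁺ ∩ R for parameter ideals of excellent domains. Aberbach [Ab] extended this to modules of finite phantom projective dimension. Brenner [B3] proved the equality for homogeneous primary ideals in two-dimensional graded domains over $\overline{\mathbb F}_p$; see Dietz [D] for extensions within graded rings. The equality fails in dimension two over $\overline{\mathbb F}_2(t)$ [BM].

### New results

**Theorem A.** *Let (R,𝔪,k) be a two-dimensional Noetherian local ring with k algebraic over 𝔽_p. For every 𝔪-primary ideal I and finitely generated module M, there are α ∈ ℚ and periodic functions β, γ: ℕ → ℚ such that*

$$\ell(M/I^{[q]}M)=\alpha q^2+\beta(e)\,q+\gamma(e)\qquad(e\gg0).$$

*In particular, e_HK(I) is rational.*

**Theorem B.** *Let k be a field of characteristic p that is not algebraic over 𝔽_p. There is an irreducible Φ ∈ k[[X,Y,Z]] such that e_HK(k[[X,Y,Z]]/(Φ)) is transcendental.*

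These theorems settle the rationality problem in dimension two for every residue field. They show that two is the least dimension in which irrational, or transcendental, multiplicities occur.

They also settle the periodicity question of [HMM]. For excellent normal rings with k algebraic over 𝔽_p, the function β is constant by [HMM], so Theorem A gives a positive answer. Over any other perfect field, the normalization of the ring in Theorem B, with the ideal (X,Y,Z), is a counterexample. Indeed, if an integer-valued function has the form αq² + βq + (eventually periodic), then α is rational.

Consider the condition

(∗) R is an excellent domain of dimension two whose residue fields at primes of height two are algebraic over 𝔽_p.

It holds, for example, for all two-dimensional domains of finite type over 𝔽_p or $\overline{\mathbb F}_p$.

**Theorem C.** *Suppose R satisfies (∗).*

1. *For finitely generated modules N ⊆ M, the tight closure of N in M is the kernel of M → (M/N) ⊗ R⁺. In particular, I\* = IR⁺ ∩ R for every ideal I.*
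2. *The ring R⁺ is coherent, and every finitely presented R⁺-module has projective dimension at most two.*

Part 2 contrasts with the non-coherence theorems of [AH] and [P].

### Method

The starting point is the key idea of [Br]. In dimension two the syzygy modules of the ideals I^{[q]} are maximal Cohen–Macaulay (MCM). An ADE ring has finitely many indecomposable MCM modules, so these syzygy modules repeat, and the repetition determines the Hilbert–Kunz function.

Frobenius preserves rank, so this idea needs finiteness only *in each rank*. That holds for every normal surface singularity over a finite field. As in [B3], we then turn periodicity into a finite cover. This leads to Theorems A and C (§§2–4).

For Theorem B (§5, independent of §§2–4) we arrange that the repetition fails. We alternate Frobenius with the cancellation of common factors from generators, an operation used in [Br, §3] and [MT]. The process is designed to compute Lech's sequence (1+θ)ⁿ − 1 − θⁿ [Le]. For transcendental θ, this sequence vanishes exactly when n is a power of p.

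## 2. Frobenius periodicity and finite covers

A *cover* of a domain R is a normal domain containing R and module-finite over it. Condition (∗) passes to covers. A local ring satisfying (∗) is F-finite [K].

Over a two-dimensional normal local domain, the MCM modules are the reflexive modules. Restriction identifies them with vector bundles on the punctured spectrum.

We use three known results.

**(Y)** A complete equicharacteristic Cohen–Macaulay isolated singularity with perfect residue field has a system of parameters that annihilates Ext¹(M,N) for all MCM modules M and all finitely generated N. See [Y, Ch. 6] and [LW, Ch. 15].

**(AE)** A complete normal two-dimensional local ring with perfect coefficient field k is the completion of a finitely generated k-algebra at a rational point. Any finitely generated module that is locally free on the punctured spectrum descends to the henselization at that point. See [Ar, Thm. 3.8] and [E, Thms. 3 and 7].

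**(LS)** If a vector bundle V on an 𝔽_p-scheme satisfies F^{c\*}V ≅ V for some c ≥ 1, then V becomes trivial after a finite étale surjective base change [LS]. The trivializing scheme parametrizes the frames fixed by the isomorphism. Locally it is a pullback of the Lang isogeny of GL_r.

The next lemma is a standard consequence of (Y).

**Lemma 2.1.** *A complete normal two-dimensional local ring R with finite residue field has finitely many isomorphism classes of MCM modules of each rank r.*

*Proof.* Let x, y be parameters as in (Y), and let M be MCM. Suppose z ∈ {x,y} is a nonzerodivisor on a finitely generated module N. For any map M → N/z²N, the induced map M → N/zN lifts to N. Indeed, its obstruction in Ext¹(M,N) is z times that of the original map.

Let M and M′ be MCM of rank r and isomorphic modulo (x²,y²). Apply the observation to the surjection M → M′/(x²,y²)M′, first with (N,z) = (M′/x²M′, y) and then with (N,z) = (M′,x). We obtain a map M → M′ that is surjective modulo (x,y). It is surjective by Nakayama's lemma. It is injective because both modules are torsion-free of rank r.

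Finally, M/(x²,y²)M has length r·ℓ(R/(x²,y²)). The finite ring R/(x²,y²) has finitely many modules of this length. ∎

**Proposition 2.2.** *Let R be a normal local ring satisfying (∗), and V a vector bundle on its punctured spectrum. Then F^{a\*}V ≅ F^{b\*}V for some a < b.*

*Proof.* Let M be the MCM module corresponding to V. Then F^{e\*}V corresponds to the reflexive hull M(e) of F^{e\*}M. The formation of M(e) commutes with flat base change. Finitely generated modules that become isomorphic after completion are isomorphic [LW, Ch. 1]. So we may assume R is complete, with coefficient field k.

By (AE), after passing to an étale neighbourhood, (R,M) is the completion of a finitely generated k-algebra and module at a rational point. The algebra, module and point descend to a finite subfield of k. Completing there gives a complete local ring (R₀,𝔪₀) with finite residue field, a flat local map R₀ → R with 𝔪₀R = 𝔪, and a module M₀ with M₀ ⊗ R = M.

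By faithful flatness, R₀ is normal of dimension two and M₀ is MCM. The modules M₀(e) all have the same rank, so two of them are isomorphic by Lemma 2.1. Now extend scalars to R. ∎

**Lemma 2.3.** *Let S be a cover of a normal Noetherian domain R, and ψ a map of finitely generated projective R-modules. Then ker(ψ ⊗ S) is the reflexive hull of (ker ψ) ⊗ S. In particular, an exact sequence 0 → P₂ → P₁ → P₀ of finitely generated projectives remains exact over S.*

*Proof.* The module ker(ψ ⊗ S) is reflexive. The natural map to it from (ker ψ) ⊗ S is an isomorphism in codimension one, because S is flat over R there. ∎

**Theorem 2.4.** *Suppose R satisfies (∗) and M is finitely generated. There is a cover S such that M ⊗ S has projective dimension at most two over S.*

*Proof.* We may assume R is normal. Write M = coker ψ, with ψ a map of finite free modules. The reflexive module ker ψ is locally free outside the finitely many singular maximal ideals of R.

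Fix one such ideal 𝔪. Let U be the punctured spectrum of R_𝔪, and V the bundle on U defined by ker ψ. By Proposition 2.2 and (LS), some F^{a\*}V is trivial on a connected finite étale cover U′ of U. Compose U′ → U with the finite map F^a. This shows that V becomes trivial on the normalization of U in a finite extension L_𝔪 of the fraction field.

Let S be the normalization of R in a finite extension containing all the L_𝔪. For each singular 𝔪, the reflexive module ker(ψ ⊗ S)_𝔪 is trivial outside a closed set of codimension two. It is therefore free. Over the other primes of R, the module ker(ψ ⊗ S) is locally free by Lemma 2.3. Thus ker(ψ ⊗ S) is projective. ∎

## 3. Proof of Theorem C

**Part 1.** The stated kernel is always contained in the tight closure. For the converse, replace M by M/N, and let u belong to the tight closure of zero. This property persists over covers and under localization.

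By Theorem 2.4 we may assume that R is normal and M has projective dimension at most two. The vanishing of u ⊗ 1 in M ⊗ R⁺ can be checked at the maximal ideals of R, so we may also assume R is local. What remains is a special case of [Ab], which we deduce directly from Smith's theorem.

Over regular rings all submodules are tightly closed [HH]. So we may assume dim R = 2, and then u ∈ H⁰_𝔪(M). Take a free resolution 0 → P₂ → P₁ → P₀ → M → 0.

For every cover S the resolution remains exact, and H⁰_𝔪(S) = H¹_𝔪(S) = 0. The two connecting homomorphisms therefore give an injection

$$\delta_S:H^0_{\mathfrak m}(M\otimes S)\hookrightarrow H^2_{\mathfrak m}(P_2\otimes S),$$

natural in S. Write the coordinates of δ_R(u) as Čech classes [z_j/(xy)], for a suitable system of parameters x, y.

There is c ≠ 0 such that c^{1/q} kills u in M ⊗ R^{1/q} for all large q. Apply δ_S with S = R^{1/q}. Since x, y is a regular sequence, we get cz_j^q ∈ (x^q,y^q). Hence z_j ∈ (x,y)\*.

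By Smith's theorem there is a cover S with z_j ∈ (x,y)S for all j. Then δ_S(u ⊗ 1) = 0, so u ⊗ 1 = 0.

**Part 2.** A finitely presented R⁺-module descends to a cover of R. By Theorem 2.4, over a larger cover it has a resolution of length at most two by finitely generated projectives. By Lemma 2.3 this stays exact over all further covers, and hence over their union R⁺. Applying this to R⁺/J shows that every finitely generated ideal J is finitely presented. ∎

## 4. Proof of Theorem A

For a matrix or vector C, let C^{[q]} denote its entrywise q-th power. The following lemma is well known; we include a proof.

**Lemma 4.1.** *Let S be a complete normal two-dimensional local ring with perfect residue field. Let J be primary to the maximal ideal, and suppose S/J has a free resolution*

$$G:\quad 0\to S^{n-1}\xrightarrow{C}S^n\xrightarrow{f}S.$$

*Then C^{[q]} and f^{[q]} give a resolution of S/J^{[q]}, and ℓ(S/J^{[q]}) = q²ℓ(S/J).*

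*Proof.* The first assertion is Lemma 2.3 for S ⊆ S^{1/q}.

The function χ(X) = Σ(−1)^i ℓ(H_i(G ⊗ X)) is additive on finitely generated modules and vanishes on modules of finite length. By the Hilbert–Burch theorem, J is generated by the maximal minors of C.

Let D be the normalization of S/P, where P has height one. It is a discrete valuation ring. We have H₂(G ⊗ D) = 0, while H₀(G ⊗ D) and H₁(G ⊗ D) both have length ℓ(D/JD). Hence χ(S/P) = χ(D) = 0.

Thus χ vanishes on torsion modules, and χ(X) = rank(X)·χ(S). Take X = S^{1/q}, which has rank q². ∎

Call a function of e *quasi-linear* if for large e it equals β(e)q + γ(e), with β and γ periodic and rational-valued.

**Lemma 4.2.** *Let D = k[[t]], with k algebraic over 𝔽_p. Let*

$$X\xrightarrow{a_e}Y\xrightarrow{b_e}Z$$

*be complexes of fixed finitely generated D-modules, with middle homology of finite length. Suppose a_e and b_e are finite sums of maps g∘h^q∘g′, where g, h, g′ are fixed maps of finitely generated D-modules and h is an endomorphism. Then the length of the middle homology is quasi-linear.*

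*Proof.* Let L be an algebraic closure of k((t)), with its valuation v: L^× → ℚ. Call a sequence in L *exponential* if for large e it equals Σ c_jλ_j^q, with finitely many fixed c_j, λ_j ∈ L. These sequences form an L-algebra. By Jordan normal form, the entries of the q-th power of a fixed square matrix are exponential.

Consider one exponential sequence. Its λ_j lie in a finite extension k′((t′)) of k((t)). Choose a basis μ_i of their k′-span with pairwise distinct valuations, and write λ_j = Σ d_{ji}μ_i. The d_{ji} lie in a finite field. Hence, on each residue class of e modulo a suitable integer, the sequence is Σ c′_iμ_i^q with fixed c′_i. On that class it is either eventually zero, or one term dominates and its valuation is eventually βq + γ.

Now present Y = coker(ρ: D^{y′} → D^y) and Z = coker(σ: D^{z′} → D^z), with σ injective. Lift a_e and b_e to matrices A_e and B_e with exponential entries, by lifting each g, h, g′. Let τ be a left inverse of σ over k((t)).

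The map w ↦ (w, τB_ew) identifies the preimage of ker b_e in D^y with the saturated submodule ker(B_e, −σ) of D^{y+z′}. The homology is the quotient of this submodule by the columns of

$$\Gamma_e=\begin{pmatrix}A_e&\rho\\ \tau B_eA_e&\tau B_e\rho\end{pmatrix}.$$

Since the homology has finite length, it is the torsion submodule of coker Γ_e. Its length is therefore the least valuation of a minor of Γ_e of size rank Γ_e. All minors of Γ_e are exponential sequences, so this length is quasi-linear. ∎

*Proof of Theorem A.* We may assume R is complete, and hence F-finite. Replacing M by a Frobenius pushforward only shifts e. A sufficiently high pushforward is killed by the nilradical, so we may assume R is reduced.

Write I = (f₁,…,f_n). Let P_i be the minimal primes with dim R/P_i = 2. By Theorem 2.4, each R/P_i has a cover S_i over which the syzygies of f = (f₁,…,f_n) are free. Let C_i be an n×(n−1) matrix whose columns form a basis of them.

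We may replace M by a direct sum of copies of itself. Doing so, we find a module N = ⊕S_i^{r_i} and a map M → N that is an isomorphism at every P_i. Choose x ∈ 𝔪 outside all P_i that kills its kernel and cokernel. By the Artin–Rees lemma, x^aM meets the kernel trivially for large a. With B = M/x^aM, we obtain an exact sequence

$$0\to M\to N\oplus B\xrightarrow{\pi}E\to0,$$

in which B and E are killed by a power y of x.

For a module X put Syz_e(X) = ker(f^{[q]}: Xⁿ → X). The snake lemma gives

$$0\to H_e\to M/I^{[q]}M\to N/I^{[q]}N\oplus B/I^{[q]}B\to E/I^{[q]}E\to0, \tag{1}$$

where H_e is the cokernel of Syz_e(N) ⊕ Syz_e(B) → Syz_e(E). By Lemma 4.1, Syz_e(N) = C^{[q]}N^{n−1}, where C acts on each summand S_i through C_i.

Consider the complex

$$(N/yN)^{n-1}\oplus B^n\longrightarrow E^n\oplus B\longrightarrow E$$

with maps (ν,b) ↦ (πC^{[q]}ν + πb, f^{[q]}b) and (ε,b′) ↦ f^{[q]}ε − πb′. Let H′_e be its middle homology and H″_e the cokernel of its last map. Projection to B gives an exact sequence

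$$0\to H_e\to H'_e\to B/I^{[q]}B\to E/I^{[q]}E\to H''_e\to0. \tag{2}$$

All terms of (1) and (2) have finite length. Together with Lemma 4.1, they give

$$\ell(M/I^{[q]}M)=q^2\,\ell(N/IN)+\ell(H'_e)-\ell(H''_e).$$

Choose t ∈ 𝔪 with (y,t) primary to 𝔪. The terms of the complex are finitely generated over k[[t]], and its maps have the form required in Lemma 4.2. Hence ℓ(H′_e) and ℓ(H″_e) are quasi-linear. ∎

## 5. Proof of Theorem B

In this section K is a finite extension of k, and (R,𝔪) is a cover of K[[u,v]]. Thus R is a complete Cohen–Macaulay local domain. Put

$$\langle f,g\rangle=\dim_k R/(f,g).$$

When finite, this number is additive with respect to products in each argument.

### 5.1. An asymptotic length

Fix finitely many elements F_i ∈ 𝔪, at least two, such that any two form a system of parameters. We call them *registers*. Put P_i = ∏_{h≠i}F_h.

Let λ = (λ_i) be a family of row vectors in R². Assume that, for each i, the entries of λ_i together with F_i generate an ideal of finite colength. For integers n_i ≥ 0 and real *weights* t_i ≥ 0, define

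$$\Delta(\lambda;n)=\dim_k\operatorname{coker}\Big(R^2\xrightarrow{(\lambda_i)}\bigoplus_iR/(F_i^{n_i})\Big),$$

$$\varphi(\lambda;t)=\limsup_{e\to\infty}\,q^{-2}\,\Delta(\lambda^{[q]};\lfloor qt\rfloor).$$

The number Δ is finite, because a nonmaximal prime contains at most one F_i. The function φ is unchanged by a simultaneous change of coordinates in GL₂(K).

**Lemma 5.1.**

(a) *For a power Q of p, we have φ(λ^{[Q]}; Qt) = Q²φ(λ;t).*

(b) *If ⟨g,F_i⟩ is finite, replacing λ_i by gλ_i increases φ by t_i⟨g,F_i⟩.*

(c) *If t_i ≤ 2, then φ depends on λ_i only modulo F_i².*

(d) *Suppose λ_i = (1,0), λ_j = (0,1) and t_i, t_j ≥ 1. Then φ is unchanged if we lower t_i and t_j by 1 and replace every other λ_h = (a_h,b_h) by (F_ia_h, F_jb_h).*

(e) *Suppose all t_i ≤ 2, and restrict to families in which every λ_i has a unit entry. Then φ depends on each λ_i only modulo (F_i²,P_i²), and 0 ≤ φ ≤ 4Σ⟨F_i,P_i⟩.*

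*Proof.* Parts (a) and (c) follow from the definition. Below, n = ⌊qt⌋.

For (b), multiplication by g^q on R/(F_i^{n_i}) is injective, and its cokernel has dimension qn_i⟨g,F_i⟩.

For (d), project the target onto R/(F_i^q) ⊕ R/(F_j^q). The composite from R² is surjective, with kernel F_i^qR ⊕ F_j^qR. So the cokernel is unchanged if we replace the source by this kernel and the target by the kernel of the projection. Now use F_i^qR/(F_i^{n_i}) ≅ R/(F_i^{n_i−q}), and likewise for j.

For (e), the image of P_i^{2q}R² is the submodule generated by P_i^{2q} in the i-th summand. We may therefore replace that summand by R/(F_i^{n_i},P_i^{2q}) without changing the cokernel. Both claims follow. ∎

### 5.2. Moves

A *configuration* ξ assigns a point ξ_i ∈ ℙ¹(K) to each register. We represent points by nonzero vectors of K², so φ(ξ;t) is defined.

A *move* consists of an ordered pair (i,j) of distinct registers and elements w_h ∈ R, for h ≠ i,j, such that

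$$F_i\equiv w_hF_j\pmod{\sqrt{(F_h)}}. \tag{3}$$

We require the residue $\bar w_h$ of w_h to lie in a finite subfield of K, and call it the *multiplier* on h. Note that (3) makes ⟨w_h,F_h⟩ finite.

The move is *legal* at ξ if ξ_i ≠ ξ_j. It then fixes ξ_i and ξ_j, and changes each other point by the rule

$$\xi_h=a\,\xi_i+b\,\xi_j\ \longmapsto\ \bar w_h\,a\,\xi_i+b\,\xi_j .$$

There is one exception. If $\bar w_h=0$ and ξ_h = ξ_i, the right side vanishes. In that case ξ_h stays unchanged, and we say that h is *stuck*.

Consider a periodic sequence of moves (i_s,j_s), s ≥ 0. Suppose they are successively legal starting from a configuration ξ^{(0)}. Let ξ^{(s)} be the configuration just before move s.

Choose a power Q of p such that, for all these moves and all relevant h,

$$\bar w_h\in\mathbb F_Q,\qquad (F_i-w_hF_j)^Q\in(F_h^2),\qquad \mathfrak m^{[Q]}\subseteq(F_h^2,P_h^2). \tag{4}$$

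Define weights

$$t_h^{(s)}=\sum_{r\ge s,\ h\in\{i_r,j_r\}}Q^{\,s-r}.$$

They are rational, periodic in s, and lie in [0,2].

**Proposition 5.2.** *We have φ(ξ^{(0)}; t^{(0)}) = Σ_{s≥0} Q^{−2s}c_s, where*

$$c_s=\sum_{h\ne i_s,j_s}t_h^{(s)}\langle F_{j_s},F_h\rangle+\sum_{h\text{ stuck at move }s}t_h^{(s)}\langle w_h,F_h\rangle .$$

*Proof.* Put φ_s = φ((ξ^{(s)})^{[Q^s]}; t^{(s)}). These numbers are bounded by Lemma 5.1(e). It therefore suffices to prove

$$\varphi_s=c_s+Q^{-2}\varphi_{s+1}.$$

Write (i,j) for move s and η = (ξ^{(s)})^{[Q^s]}. The multipliers lie in 𝔽_Q, so the move commutes with raising coordinates to the Q-th power. It thus takes η to (ξ^{(s+1)})^{[Q^s]}, with the same stuck registers as at ξ^{(s)}.

Choose coordinates with η_i = (1,0) and η_j = (0,1), and write η_h = (a_h,b_h). Apply (d). The weights become t^{(s+1)}/Q, and η_h becomes (F_ia_h, F_jb_h). The weights of registers h ≠ i,j have not changed.

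By (a), (c) and the second condition in (4), we may replace this vector by F_j·(w_ha_h, b_h). Use (b) to remove the factor F_j. If h is stuck, then b_h = 0, and we also remove the factor w_h. These removals contribute exactly c_s. Hence

$$\varphi_s=c_s+\varphi(\mu;\,t^{(s+1)}/Q)=c_s+Q^{-2}\varphi(\mu^{[Q]};\,t^{(s+1)}),$$

where every μ_h has a unit entry. Modulo 𝔪, the family μ is the result of applying the move to η.

By (e) and the third condition in (4), we may replace μ^{[Q]} by the Q-th power of this constant family. The last term is then Q^{−2}φ_{s+1}. ∎

### 5.3. A sequence of moves that recognizes powers of p

Fix θ ∈ k transcendental over 𝔽_p. Fix an integer ν ≥ 2 prime to p and a primitive ν-th root of unity $\kappa\in\bar k$. Identify $z\in\bar k$ with the point (1,z), and ∞ with (0,1).

For distinct points α, β, let ρ_{α,β} be the projective transformation aα + bβ ↦ κ^{−1}aα + bβ. In particular,

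$$\rho_{\alpha,\infty}(z)=\kappa z+(1-\kappa)\alpha. \tag{5}$$

These transformations form a nontrivial conjugacy class, closed under inverses, in the simple group $\mathrm{PGL}_2(\bar k)$. So every element of that group is a product of them. Fix such factorizations of

$$\tau_1(z)=z+1,\qquad \tau_2(z)=1/z,\qquad \tau_3(z)=(1+\theta)z,\qquad \tau_4(z)=\theta(z+1)-1.$$

Introduce a label, called a *gate*, for each factor in these four products. Introduce two further gates A and B.

Choose N prime to p and at least the number of gates. Let K be a finite extension of k containing κ, the N-th roots of unity, and the coordinates of all the points α, β in the factorizations.

In K[[u,v]] consider the pairwise coprime *curves*

$$u,\qquad v,\qquad v-u^2,\qquad l_g=v-\zeta_gu\quad(g\text{ a gate}),$$

where the ζ_g are distinct N-th roots of unity. Assign a *target* curve to each gate:

- the gates A, B and the factors of τ₁, τ₂ have target v − u²;
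- the factors of τ₃ have target l_A;
- the factors of τ₄ have target l_B.

**The ring.** Fix a gate g. Let f be its target, and let f′ be the product of all curves other than f and l_g. The ideal (f,f′) has finite colength, so

$$l_g^m=U+V,\qquad f\mid U,\quad f'\mid V,$$

for some m ≥ 1. Replacing (U,V) by (U+ff′, V−ff′) if necessary, we may assume l_g ∤ U. Then U and V are coprime nonunits, and so form a system of parameters.

In an algebraic closure of the fraction field, choose r_g, s_g with r_g^ν = −U and s_g^ν = V. Put

$$G_g=s_g-r_g,\qquad H_g=\kappa s_g-r_g.$$

Let R be a cover of K[[u,v]] containing r_g and s_g for all gates g.

**The registers.** These are

$$F_1=u^N,\qquad F_2=v^N,\qquad F_3=(v-u^2)^N,$$

together with G_g and H_g for every gate g.

The ideal (G_g,H_g) = (r_g,s_g) is 𝔪-primary. Both G_g and H_g divide s_g^ν − r_g^ν = l_g^m. Thus each register divides a power of exactly one curve, and we say it lies *over* that curve. It follows that any two registers form a system of parameters.

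**The moves.** There are three kinds.

*The gate move (G_g,H_g).* If the register F_h lies over the target of g, then r_g ∈ √(F_h), so (3) holds with w_h = κ^{−1}. For every other register outside the pair, s_g ∈ √(F_h), so (3) holds with w_h = 1. Thus, when G_g and H_g hold the points α and β, this move applies ρ_{α,β} to the registers over the target and changes nothing else.

*The move (F₂,F₁).* On gate registers take w_h = 1. On F₃ take w₃ = u^N, whose multiplier is zero.

*The move (F₃,F₁).* On registers over l_g take w_h = (ζ_g − u)^N, whose multiplier is 1. On F₂ take w₂ = (−u)^N, whose multiplier is zero.

**The configurations.** For n ≥ 1 define a configuration Ξ_n as follows.

| Registers | Points held |
|---|---|
| F₁, F₂, F₃ | ∞, 0, 0 |
| G_A, H_A | κ^{−1}(1+θ)ⁿ, ∞ |
| G_B, H_B | −1−θⁿ, ∞ |
| G_g, H_g, for the gate g of a factor ρ_{α,β} | α, β |

Starting at Ξ_n, perform the following *round* of moves. The list does not depend on n.

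1. Perform (F₃,F₁). Nothing changes, and F₂ is stuck. The purpose of this move is to give F₃ positive weight.
2. Perform gate A and then gate B. By (5), F₃ now holds
$$(1-\kappa)\big((1+\theta)^n-1-\theta^n\big).$$
3. Perform (F₂,F₁). If the displayed value is zero, F₃ is stuck at 0. Otherwise it moves to ∞.
4. Perform the gates of τ₁. Now F₃ holds 1 or ∞.
5. Perform (F₂,F₁). No register is stuck, and F₃ now holds ∞.
6. Perform the gates of τ₂. Now F₃ holds 0.
7. Perform the gates of τ₃ and τ₄. Both transformations fix ∞, and they replace n by n+1 in the entries for G_A and G_B.

Every move is legal, and the round ends at Ξ_{n+1}. Repeating it from Ξ₁ gives a periodic sequence of legal moves. Let L be the number of moves in a round.

For n ≥ 1, we have (1+θ)ⁿ = 1 + θⁿ exactly when n is a power of p. Indeed, if n = p^jn′ with n′ > 1 prime to p, the coefficient of $\theta^{p^j}$ on the left is n′ ≠ 0.

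Now apply Proposition 5.2. Every register occurs in some move, so all weights are positive. The numbers c_s are the sum of two sequences. The first is rational and periodic. The second is a fixed positive rational number at step 3 of the rounds n = p^j, and is zero otherwise. Therefore

$$\varphi(\Xi_1;t^{(0)})=a+b\sum_{j\ge0}Q^{-2Lp^j},\qquad a,b\in\mathbb Q,\quad b>0. \tag{6}$$

Mahler [Ma] proved that $\sum_j z^{p^j}$ is transcendental for algebraic z with 0 < |z| < 1. Hence (6) is transcendental.

### 5.4. The hypersurface

Write ξ = Ξ₁, t = t^{(0)} and F = ∏F_i. Define x, y ∈ 𝔪 by

$$(x,y)=\sum_iP_i^2\,\xi_i .$$

This vector is congruent to P_i²ξ_i modulo F_i². In particular, the ideal (x,y,F) is 𝔪-primary. Let λ be the family with λ_i = (x,y) for every i. By Lemma 5.1(b) and (c), the difference φ(λ;t) − φ(ξ;t) is rational.

The map R/(∏F_i^{n_i}) → ⊕R/(F_i^{n_i}) is injective, and its cokernel has dimension Σ_{i<j}n_in_j⟨F_i,F_j⟩. This follows by induction from the exact sequence

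$$0\to R/(fg)\to R/(f)\oplus R/(g)\to R/(f,g)\to0$$

for a system of parameters f, g. Put $J_q=(x^q,\,y^q,\,\prod_iF_i^{\lfloor qt_i\rfloor})$. Then

$$\omega:=\limsup_{e\to\infty}q^{-2}\dim_kR/J_q=\varphi(\lambda;t)-\sum_{i<j}t_it_j\langle F_i,F_j\rangle,$$

so ω is transcendental.

Let D be a common denominator of the t_i. Let S be a cover of R containing a D-th root of each F_i, and let d be its rank over R. Put z = ∏F_i^{t_i} ∈ S and I = (x,y,z)S. This ideal is primary to the maximal ideal of S.

We have I^{[q]} ⊆ J_qS. The quotient J_qS/I^{[q]} is cyclic and killed by (x^q,y^q,F). Its dimension over k is therefore O(q).

Also, dim_k S/J_qS = d·dim_k R/J_q + O(q). To see this, choose R-linear maps R^d → S and S → R^d whose cokernels have Krull dimension at most one, and use J_q ⊇ (x,y,F²)^{[q]}. Consequently,

$$\lim_{e\to\infty}q^{-2}\dim_kS/I^{[q]}=d\,\omega .$$

Finally, let T be the image of the map k[[X,Y,Z]] → S sending X, Y, Z to x, y, z. Since S is complete and S/I is finite-dimensional over k, the ring S is finite over T. Thus T is a two-dimensional domain, and T = k[[X,Y,Z]]/(Φ) for an irreducible Φ.

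The limit above equals rank_T(S)·e_HK(T). Hence e_HK(T) is transcendental. ∎

## References

[Ab] I. Aberbach, Tight closure in F-rational rings, *Nagoya Math. J.* 135 (1994).

[AH] I. Aberbach and M. Hochster, Finite Tor dimension and failure of coherence in absolute integral closures, *J. Pure Appl. Algebra* 122 (1997).

[Ar] M. Artin, Algebraic approximation of structures over complete local rings, *Publ. Math. IHÉS* 36 (1969).

[B1] H. Brenner, The rationality of the Hilbert–Kunz multiplicity in graded dimension two, *Math. Ann.* 334 (2006).

[B2] H. Brenner, The Hilbert–Kunz function in graded dimension two, *Comm. Algebra* 35 (2007).

[B3] H. Brenner, Tight closure and plus closure in dimension two, *Amer. J. Math.* 128 (2006).

[B4] H. Brenner, Irrational Hilbert–Kunz multiplicities, arXiv:1305.5873.

[BM] H. Brenner and P. Monsky, Tight closure does not commute with localization, *Ann. of Math.* 171 (2010).

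[Br] D. Brinkmann, The Hilbert–Kunz functions of two-dimensional rings of type ADE, arXiv preprint, 2013.

[D] G. Dietz, Tight closure of finite length modules in graded rings, *J. Algebra* 306 (2006).

[E] R. Elkik, Solutions d'équations à coefficients dans un anneau hensélien, *Ann. Sci. École Norm. Sup.* 6 (1973).

[HH] M. Hochster and C. Huneke, Tight closure, invariant theory, and the Briançon–Skoda theorem, *J. Amer. Math. Soc.* 3 (1990).

[HMM] C. Huneke, M. McDermott and P. Monsky, Hilbert–Kunz functions for normal rings, *Math. Res. Lett.* 11 (2004).

[K] E. Kunz, On Noetherian rings of characteristic p, *Amer. J. Math.* 98 (1976).

[Le] C. Lech, A note on recurring series, *Ark. Mat.* 2 (1953).

[LS] H. Lange and U. Stuhler, Vektorbündel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe, *Math. Z.* 156 (1977).

[LW] G. Leuschke and R. Wiegand, *Cohen–Macaulay Representations*, Amer. Math. Soc., 2012.

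[Ma] K. Mahler, Arithmetische Eigenschaften der Lösungen einer Klasse von Funktionalgleichungen, *Math. Ann.* 101 (1929).

[Mo] P. Monsky, The Hilbert–Kunz function, *Math. Ann.* 263 (1983).

[MT] P. Monsky and P. Teixeira, p-Fractals and power series I, II, *J. Algebra* 280 (2004) and 304 (2006).

[P] S. Patankar, Coherence of absolute integral closures, arXiv:2107.14743.

[Se] G. Seibert, The Hilbert–Kunz function of rings of finite Cohen–Macaulay type, *Arch. Math.* 69 (1997).

[Sm] K. E. Smith, Tight closure of parameter ideals, *Invent. Math.* 115 (1994).

[Tri] V. Trivedi, Semistability and Hilbert–Kunz multiplicities for curves, *J. Algebra* 284 (2005).

[Tru] H. L. Truong, Monsky's nodal cubic and the arithmetic of Frobenius invariants, arXiv:2611.30790.

[Y] Y. Yoshino, *Cohen–Macaulay Modules over Cohen–Macaulay Rings*, Cambridge Univ. Press, 1990.
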